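# Overturning near a stably stratified rest state: the sharp stability time for the inviscid 2D Boussinesq equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the stably stratified rest state of the inviscid Boussinesq equations on $\mathbb R^2$ is nonlinearly unstable, and we determine the time scale of the instability. Smooth localized perturbations of size $\varepsilon$ follow the linear flow for a time of order $\varepsilon^{-2}|\log\varepsilon|^2$. On the same time scale, there are density perturbations of size $\varepsilon$ in any prescribed Schwartz seminorm which, released from rest, overturn the stratification and develop large vorticity. This answers a question of Jurja and Widmayer.

## 1. Introduction

Write the density of a Boussinesq fluid on $\mathbb R^2$ as $-x_2+\rho$. Then $U=(u,\rho)$ solves
$$\partial_tu+u\cdot\nabla u+\nabla p=-\rho e_2,\qquad \partial_t\rho+u\cdot\nabla\rho=u_2,\qquad \operatorname{div}u=0. \tag{1.1}$$
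The stratification is stable where $\partial_2\rho<1$, and it has *overturned* where $\partial_2\rho>1$. The norm $\|U\|_{L^2}$ is conserved. The linearized flow $E(t)$ is unitary on divergence-free fields in every $H^s$.

### Previous results

Elgindi and Widmayer [EW] showed that $E(t)$ decays at the sharp rate $t^{-1/2}$, and deduced stability of data of size $\varepsilon$ up to time $\varepsilon^{-4/3}$. Jurja and Ko [JK] reached this time without localization assumptions.

The best known result is due to Jurja and Widmayer [JW], who reached time $\varepsilon^{-2}$ for smooth localized data. See [DMX] for a rotating analogue. In [JW] the behaviour beyond $\varepsilon^{-2}$ is posed as an open problem: "While it may seem natural to conjecture that solutions will eventually leave the perturbative realm described here, we are not able to give a concrete description of how this would happen."

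Known instability results concern other situations:

- Ill-posedness holds for data that are small only in critical norms [BHI, BM].
- Growth of gradients is known near Couette flow [BBCD] and for certain symmetric configurations [KPY].
- Plane internal waves, which have infinite energy, are spectrally unstable [BMP]. They are nonlinearly unstable in the forced viscous problem [BFM].

### New results

Set $\|U\|_{X_N}=\sum_{|\alpha|\le N}\|\langle x\rangle^N\partial^\alpha U\|_{L^2}$.

**Theorem 1 (stability).** *There is an absolute constant $c>0$ with the following property. Let $N\ge800$ and $0<\varepsilon\le\varepsilon_0(N)$. If $\operatorname{div}u_0=0$ and $\|U_0\|_{X_N}\le\varepsilon$, then the solution of (1.1) exists in $H^N$ for $0\le t\le cN^2\varepsilon^{-2}|\log\varepsilon|^2$, and*
$$\|U(t)-E(t)U_0\|_{H^3}+\langle t\rangle^{1/2}\|\nabla(U(t)-E(t)U_0)\|_{L^\infty}\le\varepsilon^{7/4}.$$

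**Theorem 2 (overturning).** *There is a Schwartz function $f$ with the following property. Let $\frac12<s\le1$, $N\ge1$ and $0<\varepsilon\le\varepsilon_0(N,s)$. Then there are a Schwartz function $\rho_0$ and a time $T$, with*
$$\|\rho_0-\varepsilon f\|_{X_N}\le\varepsilon^N,\qquad T\le C_sN^2\varepsilon^{-2}|\log\varepsilon|^2,$$
*such that the solution of (1.1) with data $(0,\rho_0)$ belongs to $C([0,T];H^j)$ for all $j$ and satisfies, at some point $x_*$,*
$$\partial_2\rho(T,x_*)\ge\varepsilon^{-1},\qquad \operatorname{curl}u(T,x_*)\ge\varepsilon^{-1},\qquad \|\rho(T)\|_{H^s}\ge\varepsilon^{-1}.$$

Let $T_N(\varepsilon)$ be the supremum of the times up to which every datum with $\|U_0\|_{X_N}\le\varepsilon$ has an $H^N$ solution with $\partial_2\rho<1$ everywhere. Theorem 1, together with Theorem 2 applied to $\varepsilon/(1+\|f\|_{X_N})$, gives the following.

**Corollary 3.** *The rest state is Lyapunov unstable in $H^s$ for every $s>\frac12$. For each $N\ge800$,*
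$$T_N(\varepsilon)\asymp_N\varepsilon^{-2}|\log\varepsilon|^2\qquad(\varepsilon\to0).$$

We do not prove finite-time blow-up, and we have not optimized the number $800$.

### Method

The starting point is the method of partial symmetries of Guo, Pausader and Widmayer [GPW]. For an anisotropic dispersion relation of degree zero, it obtains nonlinear decay from three ingredients: the few commuting vector fields, localization in the distance to the degenerate frequencies, and null structure.

Here the only commuting field is $S=x\cdot\nabla$. The method was implemented in Fourier space in [JW]. We implement it in physical space, using a null form identity in the style of Klainerman [Kl]. This yields approximate solutions of arbitrary order far beyond time $\varepsilon^{-2}$ (§2), and Theorem 1 follows (§3).

These approximate solutions leave behind a column that oscillates vertically with frequency $1$ and amplitude $\varepsilon t^{-1/2}$. Very short waves barely move, so they stay in the column. Those with time frequency $\frac12$ are amplified by a factor $\exp(c\varepsilon\sqrt t)$ (§4). This is the parametric subharmonic instability known in physics [Mi, KA, GM], which we detect with the short-wave equations of [FV, LH].

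We justify this growth for the linearized equation in §5. As in [Gr], an approximation of high order absorbs the exponential amplification of errors. In §6 we follow the nonlinear wave until its gradient is large, using an anisotropic analytic norm.

We use stationary phase and the Paley–Wiener theorem freely. We also use the standard local theory [CN, EW]: (1.1) is locally well posed in $H^N$ for $N\ge3$, and the solution continues as long as $\int\|\nabla U\|_\infty\,dt<\infty$.

### Notation

For fields $U,V,W$ with three components, $u,v,w$ denote the first two, and "divergence free" refers to these. Put $\xi^\perp=(-\xi_2,\xi_1)$ and $JV=(0,-V_3,V_2)$. Let $P(\xi)$ be the orthogonal projection of $\mathbb C^3$ with kernel spanned by $(\xi,0)$, and let $\mathbb P=P(D)$. Then (1.1) reads
$$\partial_tU=\mathbb P(JU-u\cdot\nabla U),$$
and $E(t)=e^{t\mathbb PJ\mathbb P}\mathbb P$. If $\hat u=z\,\xi^\perp/|\xi|$, the linear flow is
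$$\partial_tz=-\Lambda\hat\rho,\qquad \partial_t\hat\rho=\Lambda z,\qquad \Lambda(\xi)=\xi_1/|\xi|. \tag{1.2}$$
Thus $E(t)=\sum_\pm e^{\pm it\Lambda(D)}\Pi_\pm(D)$, where $\Pi_\pm$ are homogeneous of degree zero and smooth away from the origin. In particular, $S$ commutes with $E(t)$.

## 2. Approximate solutions from the scaling vector field

Fix $\nu=1/600$, and let $Y=L^{1/\nu}_{x_2}L^2_{x_1}$, with the $x_1$ norm taken first.

**Lemma 2.1.** *Let $m\in C_c^\infty(\mathbb R^2\setminus0)$ and $\Gamma_t=\mathcal F^{-1}(e^{\pm it\Lambda}m)$. Then*
$$\|\Gamma_t\|_\infty\lesssim\langle t\rangle^{-1/2},\qquad \|\Gamma_t\|_Y\lesssim\langle t\rangle^{-1/2+\nu}.$$
*If $m$ vanishes on $\{\xi_2=0\}$, then $\|\Gamma_t\|_\infty\lesssim\langle t\rangle^{-1+\nu}$.*

*Proof.* We may assume $t$ is large. Split $m$ smoothly into dyadic pieces $|\xi_2|\sim h$ with $t^{-1/2}\lesssim h\lesssim1$, and one piece $|\xi_2|\lesssim h=t^{-1/2}$.

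A computation gives $\det\nabla^2\Lambda=-\xi_2^2/|\xi|^6$. For small $h$, substitute $\xi_2=h\xi_2'$ and write $\Lambda=\operatorname{sgn}\xi_1+h^2\Lambda_h(\xi_1,\xi_2')$. The functions $\Lambda_h$ and the rescaled amplitudes are bounded in $C^\infty$. On the dyadic pieces, $|\det\nabla^2\Lambda_h|\sim1$. For $h\sim1$ no rescaling is needed.

Stationary and non-stationary phase with parameter $th^2$ bound the kernel of each piece by
$$C(th)^{-1}\Big(1+\frac{|x_1|}{th^2}+\frac{|x_2|}{th}\Big)^{-2}.$$
For the last piece $th^2=1$, so no lower bound on the Hessian is needed there. This function has supremum $O((th)^{-1})$ and $Y$ norm $O(t^{-1/2+\nu}h^\nu)$. If $m$ vanishes on the axis, each piece gains a factor $h$. Summing over $h$ proves all three bounds. ∎

For divergence-free $V$, let $\psi_V=\Delta^{-1}\operatorname{curl}v$, so that $v=\nabla^\perp\psi_V$. Define
$$[V]_t=\|V\|_2+\langle t\rangle^{\frac12}\|V\|_\infty+\langle t\rangle^{1-\nu}\|\partial_2V\|_\infty+\langle t\rangle^{\frac12-\nu}\|(\psi_V,V,\nabla V)\|_Y.$$
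Each norm appearing here is translation invariant. By Lemma 2.1, Plancherel and scaling, the part of the kernel of $E(t)$ at frequency $2^j$ contributes $O(2^{\alpha j})$ to each term, for some $\alpha\in[\frac12-\nu,3]$. Summing in $j$ gives
$$[E(t)g]_t\lesssim\|g\|_{W^{4,1}},\qquad [E(t)g]_t\lesssim R^3\|g\|_1\ \text{ if }\operatorname{supp}\hat g\subset B_R,\ R\ge1. \tag{2.1}$$

**Lemma 2.2 (null form).** *For divergence-free $V,V'$,*
$$\|v\cdot\nabla V'\|_1\lesssim\langle t\rangle^{-1+2\nu}\big([V]_t+[SV]_t\big)\big([V']_t+[SV']_t\big).$$

*Proof.* With $\psi=\psi_V$ we have $v\cdot\nabla V'=\partial_1\psi\,\partial_2V'-\partial_2\psi\,\partial_1V'$. Hence
$$x_1\,v\cdot\nabla V'=S\psi\,\partial_2V'-\partial_2\psi\,SV',\qquad x_2\,v\cdot\nabla V'=\partial_1\psi\,SV'-S\psi\,\partial_1V'.$$
It follows that
$$|v\cdot\nabla V'|\lesssim\langle x\rangle^{-1}(|v|+|S\psi|)(|\nabla V'|+|SV'|).$$
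By homogeneity, $S\psi_V=\psi_{SV}+\psi_V$. Now apply Cauchy–Schwarz in $x_1$ and Hölder in $x_2$, using $\langle x_2\rangle^{-1}\in L^{1/(1-2\nu)}(\mathbb R)$. ∎

Let $R\ge1$, and let $g$ be a real field satisfying
$$\operatorname{supp}\hat g\subset B_R,\qquad \|S^jg\|_1\le C_jR^{2j}\quad(j\ge0). \tag{2.2}$$
Define
$$U^{(1)}=\varepsilon E(t)g,\qquad U^{(n)}=-\sum_{n'+n''=n}\int_0^tE(t-t')\big(u^{(n')}\cdot\nabla U^{(n'')}\big)(t')\,dt'.$$
The Fourier transform of $U^{(n)}$ is supported in $B_{nR}$.

**Proposition 2.3.** *For all $n\ge1$, $j\ge0$ and $t\ge0$,*
$$[S^jU^{(n)}(t)]_t\le C_{n,j}\,\varepsilon R^{3+2j}\big(\varepsilon R^{10}\langle t\rangle^{2\nu}\big)^{n-1}.$$

*Proof.* The case $n=1$ follows from (2.1) and (2.2). For the induction step, note that $S$ preserves Fourier supports and the divergence-free condition, and that
$$S(v\cdot\nabla V')=Sv\cdot\nabla V'+v\cdot\nabla SV'-v\cdot\nabla V'.$$
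By Lemma 2.2, for $t'\le t$ and $n'+n''=n$,
$$\|S^j(u^{(n')}\cdot\nabla U^{(n'')})(t')\|_1\lesssim\langle t'\rangle^{-1+2\nu}\varepsilon^2R^{10+2j}\big(\varepsilon R^{10}\langle t\rangle^{2\nu}\big)^{n-2}.$$
Conclude with (2.1) and the bound
$$\int_0^t\langle t-t'\rangle^{-\theta}\langle t'\rangle^{-1+2\nu}dt'\lesssim\langle t\rangle^{2\nu-\theta},\qquad 0\le\theta\le1-\nu.\qquad∎$$

For $M\ge2$, the sum $\bar U=\sum_{n\le M}U^{(n)}$ solves
$$\partial_t\bar U=\mathbb P(J\bar U-\bar u\cdot\nabla\bar U+\mathcal R),\qquad \mathcal R=\sum_{n',n''\le M<n'+n''}u^{(n')}\cdot\nabla U^{(n'')}.$$
If $R\le\varepsilon^{-1/100}$ and $t\le\varepsilon^{-3}$, then $\varepsilon R^{10}\langle t\rangle^{2\nu}\lesssim\varepsilon^{0.89}$. Bernstein's inequality then gives
$$\|\bar U-U^{(1)}\|_{H^3}+\langle t\rangle^{\frac12}\|\bar U-U^{(1)}\|_{W^{4,\infty}}\lesssim_M\varepsilon^{1.8},\qquad \|\mathcal R\|_{H^3}\lesssim_M\varepsilon^{M/2}. \tag{2.3}$$
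The field $U=\bar U+W$ solves (1.1) if and only if $W$ is divergence free and
$$\partial_tW=\mathbb P\big((J-\mathsf A)W-\bar u\cdot\nabla W-w\cdot\nabla W-\mathcal R\big),\qquad \mathsf AW:=w\cdot\nabla\bar U. \tag{2.4}$$

## 3. Proof of Theorem 1

Take $M=N$ and $R=\varepsilon^{-1/100}$. Let $\chi\in C_c^\infty(B_{1/2};[0,1])$ be radial and equal to $1$ on $B_{1/4}$, and set
$$g=\varepsilon^{-1}\chi(D/R)\big(\chi(x/R)U_0\big).$$
Since $S^j$ is a combination of the operators $x^\alpha\partial^\alpha$ with $|\alpha|\le j$, condition (2.2) holds. Also $\|g\|_{W^{8,1}}$ is bounded by an absolute constant, and
$$\|\bar U(0)-U_0\|_{H^3}\lesssim_N\varepsilon R^{3-N}\le\varepsilon^{N/100}.$$
By (2.1) and (2.3), for $\varepsilon\le\varepsilon_0(N)$ we have $\|\bar U\|_{W^{4,\infty}}\le C\varepsilon\langle t\rangle^{-1/2}$ with $C$ absolute.

Since $J$ is skew, the usual energy estimate for (2.4) is
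$$\tfrac{d}{dt}\|W\|_{H^3}\le C\big(\|\bar U\|_{W^{4,\infty}}+\|W\|_{H^3}\big)\|W\|_{H^3}+\|\mathcal R\|_{H^3}.$$
As long as $t\le\varepsilon^{-3}$ and $\|W\|_{H^3}\le\varepsilon^3$, it follows that
$$\|W(t)\|_{H^3}\lesssim_N\varepsilon^{N/100}e^{C_0\varepsilon\sqrt t},$$
with $C_0$ absolute. Put $c=(200C_0)^{-2}$. For $t\le cN^2\varepsilon^{-2}|\log\varepsilon|^2$, the right side is at most $\varepsilon^{N/200}\le\varepsilon^4$. This closes the bootstrap. The theorem follows from (2.3) and the continuation criterion. ∎

## 4. The resonance

From now on $N$ and $s$ are fixed as in Theorem 2. Constants may depend on them, and $o(1)$ refers to $\varepsilon\to0$. Set
$$K=\Big\lceil\frac{25}{s-1/2}\Big\rceil\ge50,\qquad \lambda=\varepsilon^{-K},\qquad M=10KN,$$
$$a(t)=\frac{\varepsilon}{\sqrt{1+t}},\qquad \vartheta=t-\frac\pi4,\qquad \sigma(t)=\frac{3\sqrt3}{16}\int_0^ta(t')\,dt'.$$
Let $T$ be the first time in $\frac\pi4+4\pi\mathbb N$ with $e^{\sigma(T)}\ge(\lambda/\varepsilon)^N$. Then, for small $\varepsilon$,
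$$e^{\sigma(T)}\sim\varepsilon^{-(K+1)N},\qquad T\le3K^2N^2\varepsilon^{-2}|\log\varepsilon|^2. \tag{4.1}$$

We write $\mathcal E$ for any quantity bounded by a function $e(t)$ with $\sup_{[0,T]}e+\int_0^Te\,dt=o(1)$. Examples are
$$\varepsilon\langle t\rangle^{-1+\nu},\qquad \varepsilon^2\langle t\rangle^{-1/2+2\nu},\qquad a^2,\qquad \dot a,\qquad \varepsilon^{5/2}.$$

Choose smooth, even, nonnegative functions $m_1,m_2$ such that:

- $m_1$ is supported in $\frac14\le|\xi_1|\le\frac12$, and $\int|\xi_1|m_1\,d\xi_1=(2\pi)^{3/2}$;
- $m_2$ is supported in $[-\frac1{10},\frac1{10}]$, and $m_2\le m_2(0)=1$.

Define $f$ by
$$i\xi_1\hat f(\xi)=m(\xi):=m_1(\xi_1)\,m_2(\xi_2/\xi_1).$$
Then $f$ is real and Schwartz, odd in $x_1$ and even in $x_2$. Let $\bar U$ be the approximate solution of §2 with $g=(0,0,f)$ and $R=1$.

**Lemma 4.1.** *On $[0,T]\times\mathbb R^2$,*
$$|\partial_1\bar u_1|+|\partial_2\bar U|\lesssim\varepsilon\langle t\rangle^{-1+\nu},\qquad |\partial_1\bar\rho-i\partial_1\bar u_2|\le1.03\,a+\mathcal E. \tag{4.2}$$
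*At $x=0$ we have $\bar u=0$, and*
$$\partial_1\bar\rho-i\partial_1\bar u_2=ae^{i\vartheta}+\mathcal E,\qquad \int_t^T\partial_2\bar u_1(t',0)\,dt'=\mathcal E. \tag{4.3}$$

*Proof.* The first bound follows from Proposition 2.3 and $\partial_1\bar u_1=-\partial_2\bar u_2$. The same proposition gives $\nabla(\bar U-U^{(1)})=\mathcal E$. Every $U^{(n)}$ is odd in $x$, so $\bar u(t,0)=0$.

By (1.2), the Fourier transform of $\partial_1\rho^{(1)}-i\partial_1u_2^{(1)}$ is
$$\varepsilon\big(\cos(t|\Lambda|)+i|\Lambda|\sin(t|\Lambda|)\big)m.$$
Since $1-|\Lambda|$ vanishes on $\{\xi_2=0\}$, Lemma 2.1 gives $\partial_1\bar\rho-i\partial_1\bar u_2=\varepsilon I+\mathcal E$, where $I=\mathcal F^{-1}(e^{it|\Lambda|}m)$. With $\phi(\tau)=(1+\tau^2)^{-1/2}$,
$$I(t,x)=\frac1{(2\pi)^2}\int e^{ix_1\xi_1}|\xi_1|m_1(\xi_1)\int e^{i(t\phi(\tau)+x_2\xi_1\tau)}m_2(\tau)\,d\tau\,d\xi_1.$$
Here $\phi''(0)=-1$, and $\phi''\le-0.95$ on the support of $m_2$. By stationary phase, for $t\ge1$ the inner integral has modulus at most $1.03\sqrt{2\pi/t}+O(t^{-3/2})$, uniformly in $x_2\xi_1$. For $x_2=0$ it equals $\sqrt{2\pi/t}\,e^{i\vartheta}+O(t^{-3/2})$. This proves (4.2) and the first part of (4.3).

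For the last claim we treat the terms $U^{(n)}$ separately.

- For $n=1$, we have $\hat u_1^{(1)}=-\varepsilon\,\partial_t\big(\frac{\xi_2}{\xi_1}\cos(t\Lambda)\hat f\big)$. By Lemma 2.1, the contribution is $O(\varepsilon\langle t\rangle^{-1+\nu})$.
- For $n=2$, use the reflection $U\mapsto(-u_1,u_2,\rho)(-x_1,x_2)$. It is a symmetry of (1.1) and maps $g$ to $-g$, so it maps $U^{(n)}$ to $(-1)^nU^{(n)}$. Hence $u_1^{(2)}$ is odd in $x_1$, and the contribution vanishes.
- For $n\ge3$, Proposition 2.3 bounds the contribution by $C\varepsilon^3T^{5\nu}\le\varepsilon^{5/2}$. ∎

Let $\Phi(t,y)$ be the flow of $\bar u$, and let $F=\nabla_y\Phi$. Then $\det F=1$ and $\Phi(t,0)=0$. Put $k_*=(\frac12,\frac{\sqrt3}2)$, so that $\Lambda(k_*)=\frac12$. The next lemma shows that a suitable transported wave vector stays in resonance.

**Lemma 4.2.** *We have $F=I+o(1)$ uniformly on $[0,T]\times\mathbb R^2$. There is a vector $k=k_*+o(1)$ such that*
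$$\xi(t):=F(t,0)^{-\top}k=k_*-\tfrac{\sqrt3}2\,a\cos\vartheta\;e_1+\mathcal E. \tag{4.4}$$

*Proof.* Along any trajectory, write
$$\nabla\bar u=\begin{pmatrix}\alpha&\beta\\ \gamma&-\alpha\end{pmatrix},\qquad q=\partial_1\bar\rho,\qquad d=1-\partial_2\bar\rho,$$
so that $\beta=\partial_2\bar u_1$. A vector $\xi=F^{-\top}\xi(0)$ solves
$$\dot\xi_1=-\alpha\xi_1-\gamma\xi_2,\qquad \dot\xi_2=-\beta\xi_1+\alpha\xi_2.$$
The function $x_2-\bar\rho$ is transported up to the residual. Its gradient $(-q,d)$ therefore solves the same system with an error $O(\varepsilon^{10})$.

Set $c_1=d\xi_1+q\xi_2$ and $c_2=\xi_2/d$. Then $\xi=(c_1/d-qc_2,\;dc_2)$, and direct differentiation gives
$$\dot c_1=O(\varepsilon^{10}|\xi|),\qquad \dot c_2=-\beta c_1/d^2+O(\varepsilon^{10}|\xi|).$$
By (4.2), the quantities $q$, $d-1$ and $\int_0^T|\beta|\,dt$ are $o(1)$. Hence $\xi(t)=\xi(0)+o(|\xi(0)|)$, which proves $F=I+o(1)$.

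On the trajectory $y=0$, choose the solution with $(c_1,c_2)(T)=k_*$, and let $k=\xi(0)$. Then $c_1=\frac12+O(\varepsilon^7)$. By (4.2) and (4.3),
$$c_2(t)=\tfrac{\sqrt3}2+\tfrac12\int_t^T\beta\,dt'+O\big(\varepsilon^2\langle t\rangle^{-1+2\nu}+\varepsilon^7\big)=\tfrac{\sqrt3}2+\mathcal E.$$
Since $d=1+\mathcal E$ and $q=a\cos\vartheta+\mathcal E$, (4.4) follows. ∎

The amplitude $W(t)$ of a short wave at the origin obeys the ordinary differential equation
$$w\cdot\xi(t)=0,\qquad \dot W-(J-\mathsf A(t,0))W\in\operatorname{span}\{(\xi(t),0)\}. \tag{4.5}$$

**Lemma 4.3.** *Solutions of (4.5) satisfy $|W(t)|\lesssim e^{\sigma(t)-\sigma(t')}|W(t')|$ for $0\le t'\le t\le T$. If $W(0)=e_3$, then*
$$W(T)=e^{\sigma(T)}(V_*+o(1)),\qquad V_*=c_*(k_*^\perp,1),\qquad c_*=2^{-1/2}\cos\tfrac{3\pi}8>0.$$

*Proof.* It suffices to consider real solutions. Write $W=(zn,r)$ with $n=\xi^\perp/|\xi|$. Then (4.5) becomes
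$$\dot z=-n_2r-\big(n\cdot(\nabla\bar u)n\big)z,\qquad \dot r=(n_2-n\cdot\nabla\bar\rho)z.$$
By (4.2)–(4.4), up to errors $\mathcal E$,
$$n_2=\tfrac12-\tfrac{3\sqrt3}8a\cos\vartheta,\qquad n\cdot(\nabla\bar u)n=\tfrac{\sqrt3}4a\sin\vartheta,\qquad n\cdot\nabla\bar\rho=-\tfrac{\sqrt3}2a\cos\vartheta.$$
Thus $\zeta=z+ir$ satisfies
$$\dot\zeta=i\Big(\tfrac12-\tfrac{3\sqrt3}8a\cos\vartheta\Big)\zeta+\tfrac{i\sqrt3}{16}a\big(3e^{i\vartheta}+e^{-i\vartheta}\big)(\zeta+\bar\zeta)+\mathcal E|\zeta|.$$
Put $\zeta=e^{i(t/2+\pi/8)}Z$. The term containing $3e^{i\vartheta}\bar\zeta$ becomes $\frac{3\sqrt3}{16}a\bar Z=\dot\sigma\bar Z$. Every other term of order $a$ carries a factor $e^{\pm it}$ or $e^{-2it}$. Identifying $\mathbb C$ with $\mathbb R^2$, we get
$$\dot Z=\big(\dot\sigma\operatorname{diag}(1,-1)+aH(t)+\mathcal E\big)Z,$$
where $H$ is a fixed $2\pi$-periodic matrix of mean zero.

The substitution $Z=(I+a\int_0^tH)\tilde Z$ removes the term $aH$, at the cost of errors $O(a^2+|\dot a|)=\mathcal E$. By Duhamel's formula and Gronwall's inequality, the propagator for $Z$ from $t'$ to $t$ is therefore
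$$\operatorname{diag}\big(e^{\sigma(t)-\sigma(t')},\,e^{\sigma(t')-\sigma(t)}\big)+o(1)\,e^{\sigma(t)-\sigma(t')}.$$
This proves the upper bound.

If $W(0)=e_3$, then $Z(0)=e^{3\pi i/8}$, so $Z(T)=e^{\sigma(T)}(\cos\frac{3\pi}8+o(1))$. Finally, $e^{i(T/2+\pi/8)}=e^{i\pi/4}$ by the choice of $T$. ∎

## 5. The linearized equation in Lagrangian coordinates

Put $\mathsf F=\operatorname{diag}(F,1)$ and $W\circ\Phi=\mathsf FV$. Since $\det F=1$, the field $V$ is divergence free exactly when $W$ is. Define
$$\mathsf G=\mathsf F^\top\mathsf F,\qquad \mathsf B=\mathsf F^\top\big((J-\mathsf A\circ\Phi)\mathsf F-\partial_t\mathsf F\big),\qquad \mathsf r=\mathsf F^\top(\mathcal R\circ\Phi).$$
Composition with $\Phi$, followed by multiplication by $F^\top$, maps gradients to gradients. Hence (2.4) is equivalent to
$$\mathbb P\mathsf G\,\partial_tV=\mathbb P\big(\mathsf BV-\mathsf F^\top(v\cdot\nabla)(\mathsf FV)-\mathsf r\big),\qquad V=\mathbb PV.$$
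For any orthogonal projection $\mathbb Q$ on $L^2$, set
$$\mathcal K_{\mathbb Q}=\big(1+\mathbb Q(\mathsf G-I)\mathbb Q\big)^{-1}\mathbb Q,\qquad L_{\mathbb Q}=\mathcal K_{\mathbb Q}\mathsf B\mathbb Q.$$
The inverse is given by a Neumann series, because $\mathsf G=I+o(1)$. With $\mathcal K=\mathcal K_{\mathbb P}$ and $L=L_{\mathbb P}$, the equation becomes
$$\partial_tV=LV+\mathcal N(V,V)-\mathcal K\mathsf r,\qquad \mathcal N(V,V')=-\mathcal K\mathsf F^\top(v\cdot\nabla)(\mathsf FV'). \tag{5.1}$$

**Lemma 5.1.** *For $\mathsf C\in\{\mathsf F-I,\ \mathsf G-I,\ \mathsf B-J\}$ and $t\le T$,*
$$\int|\xi|e^{\varepsilon^2|\xi|/4}|\hat{\mathsf C}(t,\xi)|\,d\xi\lesssim\varepsilon^{-6},\qquad \|e^{\varepsilon^2|D|/2}\mathsf r\|_2\lesssim\varepsilon^{M/2}.$$
*In particular, $\|\nabla\mathsf C\|_\infty\lesssim\varepsilon^{-6}$.*

*Proof.* The field $\bar U$ has Fourier support in a fixed ball, so it is entire. For $h\in\mathbb C^2$ with $|h|\le1$, and for $|\alpha|\le2$,
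$$|\partial^\alpha\bar U(t,x+h)|\le H_t(x):=C\big(\langle\cdot\rangle^{-3}*|\bar U(t)|\big)(x),\qquad \|H_t\|_{L^2\cap L^\infty}\lesssim\varepsilon.$$
Let $H^*(y)=\int_0^TH_t(\Phi(t,y))\,dt$. Then $\|H^*\|_{L^2\cap L^\infty}\lesssim\varepsilon T=o(\varepsilon^{-2})$. Since $F$ is bounded, we also have $|F-I|\lesssim H^*$.

For real $y$ and complex $|h|\le2\varepsilon^2$, solve the flow equation starting from $y+h$, and set
$$\Delta=F(t,y)^{-1}\big(\Phi(t,y+h)-\Phi(t,y)\big).$$
Then $\Delta(0)=h$. By Taylor's formula, $|\dot\Delta|\lesssim H_t(\Phi(t,y))|\Delta|^2$ while $\Delta$ is small. So the complex flow exists on $[0,T]$, is holomorphic in $h$, and satisfies $|\Delta-h|\lesssim\varepsilon^4H^*(y)$.

By Cauchy's estimate, $|F(t,y+h)-F(t,y)|\lesssim\varepsilon^2H^*(y)=o(1)$ for $|h|\le\varepsilon^2$. For such $h$ it follows that
$$|\mathsf C(t,y+h)|\lesssim H^*(y)+H_t(\Phi(t,y)).$$
The Paley–Wiener theorem gives $\|e^{\varepsilon^2|D|/2}\mathsf C\|_2\lesssim\varepsilon^{-2}$, and Cauchy–Schwarz gives the first claim.

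The residual $\mathcal R$ also has Fourier support in a fixed ball. The same argument, with (2.3), gives the second claim. ∎

Call a positive weight $\omega(\xi)$ *admissible* if $\log\omega$ has Lipschitz constant at most $\varepsilon^{10}$. By Lemma 5.1 and Young's inequality,
$$\|\omega(D)\,\mathsf C\,\omega(D)^{-1}-\mathsf C\|_{L^2\to L^2}\lesssim\int\big(e^{\varepsilon^{10}|\xi|}-1\big)|\hat{\mathsf C}|\,d\xi\lesssim\varepsilon^4. \tag{5.2}$$

**Lemma 5.2.** *Let $\omega$ be a weight in $y$ or in $\xi$. Suppose that conjugation by $\omega$ changes each of $\mathbb Q,\mathsf G,\mathsf B$ by $O(\varepsilon^4)$ in operator norm. Then $\mathcal K_{\mathbb Q}$ is uniformly bounded in the norm $\|\omega\,\cdot\|_2$, and the propagator $\mathcal U_{\mathbb Q}$ of $L_{\mathbb Q}$ satisfies*
$$\|\omega\,\mathcal U_{\mathbb Q}(t,t')V\|_2\lesssim e^{2\sigma(t)-2\sigma(t')}\|\omega V\|_2,\qquad 0\le t'\le t\le T.$$
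*In particular, this holds when $\mathbb Q$ is a Fourier multiplier and $\omega$ is admissible.*

*Proof.* First take $\omega=1$. The propagator is the identity on $\ker\mathbb Q$ and preserves $\operatorname{ran}\mathbb Q$. For a solution in $\operatorname{ran}\mathbb Q$ we have $\langle\mathsf G\partial_tV,V\rangle=\langle\mathsf BV,V\rangle$. Since $J$ is skew,
$$\tfrac12\tfrac d{dt}\|\mathsf FV\|_2^2=-\operatorname{Re}\langle(\mathsf A\circ\Phi)\mathsf FV,\mathsf FV\rangle.$$
By (4.2), for every $W\in\mathbb C^3$,
$$|\mathsf AW\cdot\overline W|\le1.03\,a\,|W_1|\,|(W_2,W_3)|+\mathcal E|W|^2\le(0.515\,a+\mathcal E)|W|^2.$$
Since $2\dot\sigma=\frac{3\sqrt3}8a>0.64\,a$, the bound follows.

For general $\omega$, the Neumann series shows that conjugation changes $\mathcal K_{\mathbb Q}$ and $L_{\mathbb Q}$ by $O(\varepsilon^4)$. Since $\varepsilon^4T=o(1)$, Duhamel's formula and Gronwall's inequality finish the proof. ∎

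Thus no linear solution grows faster than the square of the resonant one. This is what will control the quadratic term in §6.

Fix a real Schwartz function $\varphi$ with $\hat\varphi\in C_c^\infty$ and $\varphi(0)>0$. Write $\mathcal U=\mathcal U_{\mathbb P}$, and set
$$\delta=\varepsilon^{11},\qquad \varphi_\lambda(y)=\delta^{-1}\varphi(y/\delta)e^{i\lambda k\cdot y},\qquad V^\sharp(t)=\mathcal U(t,0)(\varphi_\lambda e_3).$$

**Proposition 5.3.** *For $t\le T$,*
$$\|e^{\delta|D-\lambda k|}V^\sharp(t)\|_2\lesssim e^{2\sigma(T)},\qquad \|V^\sharp(t)\|_2\lesssim e^{\sigma(t)}. \tag{5.3}$$
*Moreover, $\|e^{-\sigma(T)}V^\sharp(T)-\varphi_\lambda V_*\|_2=o(1)$.*

*Proof.* **Step 1: frequency localization.** The weight $e^{\delta|\xi-\lambda k|}$ is admissible, so Lemma 5.2 gives the first bound in (5.3). By (4.1), the part of $V^\sharp$ with $|\xi-\lambda k|\ge\varepsilon^{-12}$ has norm $O(\varepsilon^j)$ for every $j$.

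**Step 2: a comparison formula.** Write $L=\mathcal T^{-1}\mathcal S$, with $\mathcal T=1+\mathbb P(\mathsf G-I)\mathbb P$ and $\mathcal S=\mathbb P\mathsf B\mathbb P$. If $L'$ is built in the same way from $\mathbb P',\mathsf G',\mathsf B'$, then
$$L-L'=\mathcal T^{-1}\big((\mathcal S-\mathcal S')-(\mathcal T-\mathcal T')L'\big).$$
By telescoping, $L-L'$ is a finite sum of terms of the form
$$(\text{bounded operator})\cdot(\mathbb P-\mathbb P',\ \mathsf G-\mathsf G'\text{ or }\mathsf B-\mathsf B')\cdot(\text{product of primed operators}). \tag{5.4}$$

**Step 3: spatial localization.** With $\chi$ as in §3, let $\mathbb Q$ be the projection with symbol
$$P\big(k+\chi(\xi/\lambda-k)(\xi/\lambda-k)\big).$$
This symbol equals $P(\xi)$ for $|\xi-\lambda k|\le\lambda/4$. The primed operators in (5.4) are bounded for the weight of Step 1, so
$$\|(L-L_{\mathbb Q})V^\sharp\|_2\lesssim e^{-\delta\lambda/4}e^{2\sigma(T)}.$$
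By Lemma 5.2, $V^\sharp$ differs from $\tilde V=\mathcal U_{\mathbb Q}(t,0)(\varphi_\lambda e_3)$ by $O(\varepsilon^4)$ in $L^2$.

The operator $\mathbb Q-P(k)$ is convolution with $\lambda^2\Theta_0(\lambda y)$, where $\Theta_0$ is bounded in the Schwartz class. Therefore conjugation by $\omega(y)=(1+|y|/\delta)^j$ changes $\mathbb Q$ by $O_j((\lambda\delta)^{-1})=O(\varepsilon^4)$. It does not change $\mathsf G$ or $\mathsf B$.

Lemma 5.2 now gives $\|\omega\tilde V\|_2\lesssim_je^{2\sigma(T)}$. Taking $j$ large, we obtain
$$\|V^\sharp\|_{L^2(|y|\ge\varepsilon^{10})}\lesssim\varepsilon^4.$$

**Step 4: freezing coefficients.** Let $L_0(t)$ be the $3\times3$ matrix built from $P(k)$, $\mathsf G(t,0)$ and $\mathsf B(t,0)$. The primed operators in (5.4) are now constant matrices.

On $|\xi-\lambda k|\le\varepsilon^{-12}$ we have $P(\xi)-P(k)=O(\varepsilon^4)$. On $|y|\le\varepsilon^{10}$, Lemma 5.1 shows that $\mathsf G$ and $\mathsf B$ differ from their values at $0$ by $O(\varepsilon^4)$. Steps 1 and 3 therefore give
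$$\|(L-L_0)V^\sharp\|_2\lesssim\varepsilon^4(1+\|V^\sharp\|_2).$$

The matrix $L_0$ vanishes on $\ker P(k)$. On $\operatorname{ran}P(k)$, the equation $\dot V=L_0V$ is exactly (4.5) for $W=\mathsf F(t,0)V$. By Lemma 4.3, its propagator satisfies
$$|\mathcal U_0(t,t')|\lesssim e^{\sigma(t)-\sigma(t')},\qquad \mathcal U_0(T,0)e_3=e^{\sigma(T)}(V_*+o(1)).$$
Duhamel's formula and Gronwall's inequality yield
$$\|V^\sharp(t)-\varphi_\lambda\,\mathcal U_0(t,0)e_3\|_2\lesssim\varepsilon^4Te^{\sigma(t)}=o(e^{\sigma(t)}).$$
This proves the remaining claims. ∎

## 6. The nonlinear wave

The gradient of the wave will become large, so Sobolev energy estimates are not enough. We use instead that $v\cdot\nabla V'$ vanishes for divergence-free waves whose nonzero frequencies are all parallel to $k$.

Put $\kappa=\varepsilon^{12}$, and define
$$b(\xi)=1+\kappa|\xi|,\qquad \ell(\xi)=1+\kappa|\xi\wedge k|+|\xi|/\lambda,\qquad |V|_\tau=\|\ell^3b^{-1/2}e^{\tau\ell}\hat V\|_2\quad(0\le\tau\le2).$$
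We write $\ell V$ for $\ell(D)V$. The weights defining $|V|_\tau$ and $|\ell V|_\tau$ are even and admissible. Since $b\le\kappa\lambda\ell$,
$$\|V\|_2+\lambda^{-1}\|\nabla V\|_2\lesssim(\kappa\lambda)^{1/2}|V|_0. \tag{6.1}$$

**Lemma 6.1.** *If $V$ is divergence free, then*
$$|\mathcal N(V,V')|_\tau\lesssim\lambda\varepsilon^{-13}\big(|\ell V|_\tau|V'|_\tau+|V|_\tau|\ell V'|_\tau\big).$$

*Proof.* By (5.2) and Lemma 5.2, the operators $\mathcal K$, $\mathsf F$ and $\mathsf F^\top$ are bounded in these norms. So it suffices to estimate $v\cdot\nabla V'$.

Let $\xi=\xi'+\xi''$, and use primes for the values of $b$ and $\ell$ at $\xi'$ and $\xi''$. Incompressibility gives $|\hat v(\xi')\cdot\xi''|=|\hat v(\xi')|\,|\xi'\wedge\xi''|/|\xi'|$. Moreover,
$$\frac{|\xi'\wedge\xi''|}{|\xi'|}\lesssim|\xi''\wedge k|+\frac{|\xi'\wedge k|}{|\xi'|}|\xi''|\lesssim\frac1\kappa\Big(\ell''+\frac{\ell'}{b'}b''\Big)\lesssim\frac{\lambda\ell'\ell''}{b'}.$$
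Multiply by the ratio of the weights, and use $\ell\le\ell'+\ell''$ and $b''\le b+b'$. The resulting symbol is at most a constant times
$$\frac{\lambda\ell^3}{(\ell'\ell'')^2}\Big(\frac{b''}{bb'}\Big)^{1/2}\lesssim\lambda\,\frac{\ell'+\ell''}{\min(\ell',\ell'')^2}\big(b^{-1/2}+b'^{-1/2}\big).$$
It remains to prove, for $\zeta,\tilde\zeta\in\{\xi,\xi',\xi''\}$ and nonnegative $g_1,g_2,g_3$, that
$$\iint\ell(\zeta)^{-2}b(\tilde\zeta)^{-1/2}g_1(\xi')g_2(\xi'')g_3(\xi)\,d\xi'd\xi''\lesssim\varepsilon^{-13}\prod_i\|g_i\|_2. \tag{6.2}$$

As in the set-size estimate of [GPW, Appendix A.2], we treat the two directions separately. Use coordinates $\zeta_\parallel$ along $k$ and $\zeta_\perp$ across $k$. Let
$$\Theta(r)=(1+\kappa|r|)^{-1/2}(1+|r|/\lambda)^{-1}.$$
Both factors decrease in $|r|$, so
$$\ell(\zeta)^{-2}b(\tilde\zeta)^{-1/2}\lesssim(1+\kappa|\zeta_\perp|)^{-1}\big(\Theta(\zeta_\parallel)+\Theta(\tilde\zeta_\parallel)\big).$$
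In one dimension, Cauchy–Schwarz bounds such a trilinear form, with a weight depending on any one of the three frequencies, by the $L^2$ norm of the weight. Apply this in each direction in turn. The two $L^2$ norms are $O(\kappa^{-1/2})$ and $O((\kappa^{-1}\log\lambda)^{1/2})$. Their product is $O(\varepsilon^{-13})$, which proves (6.2). ∎

### Proof of Theorem 2

**Construction.** We use a Cauchy–Kovalevskaya norm of the type introduced in [Ca]. Let $\tau(t)=2-t/T$. On real divergence-free fields $V\in C([0,T];L^2)$, define
$$\|V\|_*=\sup_{t\le T}\ \sup_{0\le\tau<\tau(t)}e^{\sigma(T)-\sigma(t)}\Big(|V(t)|_\tau+(\tau(t)-\tau)^{1/2}|\ell V(t)|_\tau\Big).$$
Let $\|V\|_*,\|V'\|_*\le1$. By Lemma 6.1, for $j=0,1$,
$$|\ell^j\mathcal N(V,V')(t')|_\tau\lesssim\lambda\varepsilon^{-13}e^{2\sigma(t')-2\sigma(T)}(\tau(t')-\tau)^{-1/2-j}.$$
The case $j=1$ follows from the case $j=0$ at radius $(\tau+\tau(t'))/2$.

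Define $\mathcal B(V,V')(t)=\int_0^t\mathcal U(t,t')\mathcal N(V,V')(t')\,dt'$. When we apply Lemma 5.2, the exponential factors combine to $e^{2\sigma(t)-2\sigma(T)}\le e^{\sigma(t)-\sigma(T)}$. Also,
$$\int_0^t(\tau(t')-\tau)^{-1/2-j}dt'\lesssim T(\tau(t)-\tau)^{-j/2}\qquad(j=0,1).$$
Since $T\le\varepsilon^{-3}$, we conclude that
$$\|\mathcal B(V,V')\|_*\lesssim\lambda\varepsilon^{-16}\|V\|_*\|V'\|_*. \tag{6.3}$$

Now set
$$\eta=\varepsilon^{23}\lambda^{-1/2},\qquad V_{\rm lin}=\eta e^{-\sigma(T)}\operatorname{Re}V^\sharp,\qquad V_{\rm res}=-\int_0^t\mathcal U(t,t')\mathcal K\mathsf r\,dt'.$$
On $|\xi-\lambda k|\le\kappa^{-1}$ we have $\ell\sim1$ and $b\sim\kappa\lambda$. Outside this set, $\ell^4e^{2\ell}\lesssim e^{-1/(2\varepsilon)}e^{\delta|\xi-\lambda k|}$. Hence (5.3) and (4.1) give
$$\|V_{\rm lin}\|_*\lesssim\eta(\kappa\lambda)^{-1/2}=\varepsilon^{17}/\lambda.$$
By Lemmas 5.1 and 5.2 and the choice $M=10KN$,
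$$\|V_{\rm res}\|_*\lesssim Te^{3\sigma(T)}\varepsilon^{M/2}\lesssim\varepsilon^{18}/\lambda.$$

By (6.3), the map $V\mapsto V_{\rm lin}+V_{\rm res}+\mathcal B(V,V)$ is a contraction on a ball of radius $C\varepsilon^{17}/\lambda$. Its fixed point solves (5.1) and satisfies
$$\|V-V_{\rm lin}\|_*\lesssim\varepsilon^{18}/\lambda. \tag{6.4}$$

The norm $\|\cdot\|_*$ controls every Sobolev norm, and all derivatives of $F$ are bounded. So
$$U=\bar U+W,\qquad W=(\mathsf FV)\circ\Phi^{-1},$$
solves (1.1) and lies in $C([0,T];H^j)$ for all $j$. Its initial data are
$$u_0=0,\qquad \rho_0=\varepsilon f+\eta e^{-\sigma(T)}\operatorname{Re}\varphi_\lambda.$$
Since $\|\varphi_\lambda\|_{X_N}\lesssim\lambda^N$, the choice of $T$ gives $\|\rho_0-\varepsilon f\|_{X_N}\le C\eta\varepsilon^N\le\varepsilon^N$. The required bound on $T$ is (4.1).

**The solution at time $T$.** Combine (6.1), (6.4) and Proposition 5.3. The frequency localization in (5.3) converts the $L^2$ asymptotics of $V^\sharp(T)$ into asymptotics for its gradient. We obtain
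$$V(T)=\eta\,(\operatorname{Re}\varphi_\lambda)V_*+Z,\qquad \|Z\|_2+\lambda^{-1}\|\nabla Z\|_2=o(\eta). \tag{6.5}$$

In particular, the part of $V_3(T)$ at frequencies $|\xi|\ge\lambda/2$ has $L^2$ norm at least $c\eta$. Therefore
$$\|V_3(T)\|_{H^s}\gtrsim\lambda^s\eta=\varepsilon^{23-K(s-1/2)}\ge\varepsilon^{-2}.$$
Composition with $\Phi$ is uniformly bounded on $L^2$ and $H^1$, hence on $H^s$. Since $V_3=W_3\circ\Phi$ and $\|\bar\rho\|_{H^1}\lesssim\varepsilon$, we get $\|\rho(T)\|_{H^s}\ge\varepsilon^{-1}$.

Next, $(\nabla W)\circ\Phi=\nabla(\mathsf FV)F^{-1}$, where $F=I+o(1)$ and $|\nabla\mathsf F|\lesssim\varepsilon^{-6}=o(\lambda)$. So (6.5) gives, at time $T$,
$$\frac{(\nabla W)\circ\Phi}{\lambda\eta}=-\delta^{-1}\varphi(y/\delta)\sin(\lambda k\cdot y)\;V_*\otimes k_*+o(1)\quad\text{in }L^2.$$
The scalar factor $-\delta^{-1}\varphi(y/\delta)\sin(\lambda k\cdot y)$ exceeds $c/\delta$ on a set of measure at least $c\delta^2$. By Chebyshev's inequality, the error is $o(1/\delta)$ at some point $y_*$ of this set. At $x_*=\Phi(T,y_*)$ we therefore have
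$$\nabla W(T,x_*)=\mu\,(V_*\otimes k_*+o(1)),\qquad \mu\gtrsim\lambda\eta/\delta=\lambda^{1/2}\varepsilon^{12}\ge\varepsilon^{-13}.$$
Recall that $V_*=c_*(k_*^\perp,1)$ and $\nabla\bar U=O(\varepsilon)$. It follows that
$$\partial_2\rho(T,x_*)=\mu\big(\tfrac{\sqrt3}2c_*+o(1)\big),\qquad \operatorname{curl}u(T,x_*)=\mu\,(c_*+o(1)).$$
Both exceed $\varepsilon^{-1}$ for small $\varepsilon$. ∎
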